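\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^{3}}
\newcommand{\Sp}{\mathbb{S}^{2}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bS}{\mathbf{\Sigma}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Mod}{Mod}

\title[Heat kernel asymptotics and typical ends]{Heat kernel asymptotics and limit sets for hyperbolic manifolds with typical degenerate ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
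We find the exact long time asymptotics of the heat kernel on geometrically infinite hyperbolic $3$-manifolds with finitely generated fundamental group and no cusps, for almost every choice of ending laminations. For the corresponding Kleinian groups we deduce an asymptotic formula for the number of orbit points and their equidistribution. If the limit set is not the whole sphere, we also obtain the exact rate in the Ahlfors measure theorem and show that the limit set has positive finite measure in Sullivan's iterated logarithm gauge.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a finitely generated non-elementary Kleinian group without elliptic or parabolic elements, let $M=\HH/\Gamma$, and denote by $p_{t}(x,y)$ the kernel of the heat semigroup $e^{t\Delta}$ on $M$. This paper is concerned with the exact behaviour of $p_{t}(x,y)$ as $t\to\infty$, and with its consequences for the \emph{orbital function}
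$$N(x,y,r)=\#\{\gamma\in\Gamma: d(x,\gamma y)\leq r\}$$
and for the limit set $\Lambda\subset\Sp$.

If $\Gamma$ is convex cocompact with critical exponent $\delta$, then $N(x,y,r)\sim c(x)c(y)e^{\delta r}$, the orbits equidistribute, and $\Lambda$ has positive finite $\delta$-dimensional Hausdorff measure (see \cite{LP,Ro,Su1}). Otherwise $M$ has a \emph{degenerate end}. Such an end is homeomorphic to $S\times(0,\infty)$ for a closed surface $S$, and its geometry is encoded by a lamination on $S$, the \emph{ending lamination}. In this case $\Lambda$ has dimension two \cite{BJ1}, and it is either the whole sphere or a set of zero area \cite{Ca1,Ag2,CG}.

A. Boulanger proved in \cite{Bo2} that $N(x,x,r)\sim\frac{\pi}{2}e^{2r}p_{r/2}(x,x)$ whenever the heat kernel has a polynomial lower bound. He asked whether, under pinched curvature, an end of infinite volume and polynomial growth forces such a bound. This question motivated the work \cite{GS} of A. Grigor'yan and P. S\"urig, which is our starting point. Using a harmonic function of unit flux on the end and the associated $h$-transform, they obtained $p_{t}(x,x)\geq c_{x}t^{-\alpha}$, for some $\alpha$, under Harnack and non-collapsing hypotheses. They also showed that an upper bound on the volume alone does not suffice.

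More is known if the injectivity radius of $M$ is bounded below. Then, by \cite{Bo1,Bo2}, $p_{t}(x,x)\simeq t^{-\theta}$ and $N(x,x,r)\simeq e^{2r}r^{-\theta}$, where $\theta=\frac12$ if $\Lambda=\Sp$ and $\theta=\frac32$ otherwise. In the latter case C. Bishop and P. Jones \cite{BJ2} proved the conjecture of D. Sullivan \cite{Su2} that $\Lambda$ has positive finite Hausdorff measure $\mathcal{H}^{\Phi}$ for the gauge
\begin{equation}\label{gauge}
\Phi(s)=s^{2}\sqrt{\log\tfrac1s\,\log\log\log\tfrac1s}.
\end{equation}
However, the injectivity radius is bounded below only for a Lebesgue null set of ending laminations (cf. \cite{Mi1}). Moreover, as far as we know, an explicit asymptotic formula for $p_{t}$ or $N$ has been available only when $M$ covers a closed manifold, so that Floquet theory applies \cite{Ep}.

Here we treat almost every lamination and obtain exact asymptotics. For each genus $g\geq2$ we find a constant $v(g)>0$ and a set of projective measured laminations of full Lebesgue measure, which we call \emph{typical}, such that the following holds. Suppose that the degenerate ends $\Omega_{1},\dots,\Omega_{k}$ of $M$ have genera $g_{1},\dots,g_{k}$ and typical ending laminations, and put $v_{i}=v(g_{i})$. If $\Lambda=\Sp$, then
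\begin{equation}\label{intro1}
p_{t}(x,y)\sim\frac{1}{\sum_{i}\sqrt{v_{i}}}\,\frac{1}{\sqrt{\pi t}},\qquad
N(x,y,r)\sim\frac{\sqrt{\pi/2}}{\sum_{i}\sqrt{v_{i}}}\,\frac{e^{2r}}{r^{1/2}}.
\end{equation}
If $\Lambda\neq\Sp$, then the Green function $G(x,z)$ has a positive limit $h_{i}(x)$ as $z\to\infty$ in $\Omega_{i}$, and
\begin{equation}\label{intro2}
p_{t}(x,y)\sim\frac{\sum_{i}\sqrt{v_{i}}\,h_{i}(x)h_{i}(y)}{2\sqrt{\pi}\,t^{3/2}},\qquad
N(x,y,r)\sim\sqrt{\frac{\pi}{2}}\sum_{i}\sqrt{v_{i}}\,h_{i}(x)h_{i}(y)\,\frac{e^{2r}}{r^{3/2}}.
\end{equation}
In this case we also have
\begin{equation}\label{intro3}
\sigma(\Lambda_{s})\sim\sqrt{\frac{2}{\pi}}\,\frac{\sum_{i}\sqrt{v_{i}}\,h_{i}(o)}{\sqrt{\log(1/s)}}\quad(s\to0)
\qquad\text{and}\qquad 0<\mathcal{H}^{\Phi}(\Lambda)<\infty,
\end{equation}
where $\Lambda_{s}$ is the $s$-neighbourhood of $\Lambda$, $\sigma$ is the normalized area on $\Sp$, and $o$ is the centre of the ball model. The same formulas hold, with other constants $v_{i}$, for the attracting laminations of pseudo-Anosov maps and for almost all limits of random walks on the mapping class group.

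Section \ref{sechk} contains the analytic part. We call an end \emph{regular with density $v$} if its volume and its electrical resistance grow linearly, with ratio $v$, along a sequence of cross-sections of bounded geometry. Nothing is assumed about the injectivity radius between the sections. \textbf{Theorem \ref{thmheat}} gives the heat kernel asymptotics in (\ref{intro1}) and (\ref{intro2}) when all degenerate ends are regular. As in \cite{GS}, the main tool is a harmonic function of unit flux. We use it to compute the $\lambda$-capacity of the end as $\lambda\to0$, and then apply a Tauberian theorem.

In Section \ref{sectyp} we prove \textbf{Theorem \ref{thmtypical}} and Corollary \ref{corleb}, which say that almost every end is regular, with a density that is not random. The proof combines the subadditive ergodic theorem with the bi-Lipschitz classification of ends. Related results for closed random $3$-manifolds are the law of large numbers for the volume in \cite{Vi} and the eigenvalue estimates in \cite{BGH}.

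Section \ref{secapp} is devoted to the group $\Gamma$. \textbf{Theorem \ref{thmcount}} gives the asymptotics of $N$ and the equidistribution of orbits. \textbf{Theorems \ref{thmarea}} and \textbf{\ref{thmhaus}} give (\ref{intro3}) in a stronger form, which identifies both the Minkowski content and the Hausdorff measure of $\Lambda$ with conformal measures.

Two questions are left open. We do not compute $v(g)$, and we do not treat ends adjacent to cusps, for which we expect additional logarithmic factors.

NOTATION. We write $f\sim g$ if $f/g\to1$, and $f\simeq g$ if $f/g$ stays between two positive constants. The letters $c,C$ stand for positive constants that may change from line to line. The Riemannian measure is denoted by $\mu$, and $\langle f,g\rangle=\int fg\,d\mu$.

\section{Heat kernel asymptotics}\label{sechk}

From now on $\Gamma$ is as above and is not convex cocompact. By the tameness theorem \cite{Ag2,CG} and by \cite{Ca1}, the complement of a suitable compact set in $M$ is a finite union of ends with smooth boundary, each homeomorphic to $S\times(0,\infty)$ with $S$ a closed surface of genus at least two. An end is either \emph{flaring}, and then lies outside the convex core, or \emph{degenerate}, and then lies inside it. Flaring ends exist if and only if $\Lambda\neq\Sp$. Let $\Omega_{1},\dots,\Omega_{k}$, $k\geq1$, be the degenerate ends and set $M_{0}=M\setminus\bigcup_{i}\Omega_{i}$. We use the same letters for points and functions on $M$ and their lifts to $\HH$, and we assume that $o$ is an interior point of $M_{0}$.

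\subsection{Sections and resistance}

Let $E\cong S\times\mathbb{R}$ be either a degenerate end, with $\partial E$ placed at $-\infty$, or a complete hyperbolic manifold without cusps.

\begin{defin}
A \emph{section} of $E$ is a connected closed embedded surface $\Sigma$, at distance at least $1$ from $\partial E$, that separates $-\infty$ from $+\infty$. We allow images of smooth surfaces under bi-Lipschitz homeomorphisms. The two sides of $\Sigma$ are denoted by $E^{-}(\Sigma)$ and $E^{+}(\Sigma)$, and $\Sigma<\Sigma'$ means that $\Sigma'\subset E^{+}(\Sigma)$. We call $\Sigma$ a \emph{$D$-section} if its diameter is at most $D$ and the injectivity radius is at least $1/D$ on $\Sigma$.
\end{defin}

The signed volume between two sections is
$$V(\Sigma,\Sigma')=\int_{E}\left(1_{E^{-}(\Sigma')}-1_{E^{-}(\Sigma)}\right)d\mu.$$
If $\Sigma<\Sigma'$, the \emph{resistance} $\Res(\Sigma,\Sigma')$ is the reciprocal of the infimum of $\int|\nabla f|^{2}d\mu$ over the Lipschitz functions equal to $0$ on $\Sigma$ and to $1$ on $\Sigma'$. We then put $\Res(\Sigma',\Sigma)=-\Res(\Sigma,\Sigma')$. For intersecting sections the resistance is $0$.

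In this subsection the constants depend only on $D\geq1$. Fix $\epsilon\leq1/(4D)$ smaller than half the Margulis constant, and call a point \emph{thick} if the injectivity radius there is at least $\epsilon$. The remaining points form solid tori with disjoint closures, the \emph{tubes}, which meet no $D$-section. The distance $\varrho$ to the core geodesic of a tube satisfies $\Delta\varrho=\tanh\varrho+\coth\varrho\geq2$. Hence
\begin{equation}\label{tube}
\int f^{2}d\mu\leq\int|\nabla f|^{2}d\mu\quad\text{if $f$ is Lipschitz and vanishes outside a tube.}
\end{equation}

\begin{lemma}\label{lemchain}
Let $W$ be the compact region between two $D$-sections $\Sigma<\Sigma'$. Any two thick points of $W$ are joined by a chain of at most $C(\mu(W)+1)$ balls of radius $\epsilon/4$, which are centred at thick points of $W$ and whose doubles have bounded overlap.
\end{lemma}

\begin{proof}
The tubes have connected boundaries and miss $\partial W$, so the thick part of $W$ is connected. A maximal $\epsilon/8$-separated subset of it has at most $C(\mu(W)+1)$ points, because the unit neighbourhood of $\partial W$ has bounded volume. The chain is chosen among the balls centred at these points.
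\end{proof}

\begin{lemma}\label{lemgrad}
Let $x$ be thick and let $w$ be smooth in $B=B(x,\epsilon)$. Assume that $|\Delta w|\leq L$ in $B$ and that
\begin{equation}\label{levels}
\int_{B\cap\{a<w<b\}}|\nabla w|^{2}d\mu\leq L(b-a)\quad\text{for all }a<b.
\end{equation}
Then $|\nabla w|\leq CL$ in $B(x,\epsilon/4)$.
\end{lemma}

\begin{proof}
We may assume that $L=1$. Put $\omega(r)=\sup_{B(x,r)}|\nabla w|$. If $y\in B(x,r)$ and $r+s<\epsilon$, then by (\ref{levels}) the energy of $w$ in $B(y,s)$ is at most $2s\,\omega(r+s)$. The interior gradient estimate gives
$$\omega(r)\leq Cs^{-1}\omega(r+s)^{1/2}+C\leq\tfrac18\,\omega(r+s)+Cs^{-2}.$$
It remains to iterate this, starting from $r=\epsilon/4$, with $s=2^{-j}\epsilon$, $j\geq2$.
\end{proof}

\begin{lemma}\label{lemres}
For all $D$-sections $\Sigma,\Sigma',\Sigma''$ we have
\begin{gather}
|\Res(\Sigma,\Sigma'')-\Res(\Sigma,\Sigma')-\Res(\Sigma',\Sigma'')|\leq C,\label{additive}\\
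|\Res(\Sigma,\Sigma')|\leq C(|V(\Sigma,\Sigma')|+1).\label{resvol}
\end{gather}
If $\Sigma_{0}<\dots<\Sigma_{j}$ are $D$-sections at mutual distances at least $1$, then
\begin{equation}\label{reslow}
\Res(\Sigma_{0},\Sigma_{j})\geq cj.
\end{equation}
\end{lemma}

\begin{proof}
Take a smooth compact product region that contains the open unit neighbourhoods of the sections. Let $u$ be the harmonic function in this region which vanishes on the lower boundary, equals a positive constant on the upper one, and has unit flux. By the co-area formula, $u$ satisfies (\ref{levels}) with $L=1$, and the resistance between $\{u\leq a\}$ and $\{u\geq b\}$ is $b-a$. By Lemma \ref{lemgrad} the oscillation of $u$ on each of the sections is at most $C$. By the maximum principle, $u\leq\max_{\Sigma}u$ on the negative side of $\Sigma$ and $u\geq\min_{\Sigma}u$ on the positive side. The monotonicity of capacity now gives
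\begin{equation}\label{resu}
|\Res(\Sigma,\Sigma')-(u(z')-u(z))|\leq C\quad\text{for }z\in\Sigma,\ z'\in\Sigma'.
\end{equation}
This implies (\ref{additive}) and, together with Lemmas \ref{lemchain} and \ref{lemgrad}, also (\ref{resvol}). For (\ref{reslow}), use a test function that increases by $1/j$ across the layer of width $1$ following each of $\Sigma_{0},\dots,\Sigma_{j-1}$. Its energy is at most $C/j$.
\end{proof}

\subsection{Regular ends}

\begin{defin}
A degenerate end $\Omega$ is \emph{regular with density} $v\in(0,\infty)$ if there are $D\geq1$, $\alpha>0$ and $D$-sections $\Sigma_{1}<\Sigma_{2}<\cdots$ at mutual distances at least $1$ such that
$$\Res(\Sigma_{1},\Sigma_{n})\sim\alpha n\quad\text{and}\quad V(\Sigma_{1},\Sigma_{n})\sim v\alpha n\quad\text{as }n\to\infty.$$
\end{defin}

Note that $d(\Sigma_{n},\Sigma_{m})\geq|n-m|$. By (\ref{additive}), any smaller end is regular with the same density.

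Following \cite[Section 2.1]{GS}, we let the upper boundary in the proof of Lemma \ref{lemres} go to infinity, keeping $\partial\Omega$ as the lower one. By (\ref{resu}) and the maximum principle, the functions so obtained are locally uniformly bounded. A subsequence converges to a harmonic function $u$ in $\Omega$ which vanishes on $\partial\Omega$, has unit flux, and equals $\Res(\Sigma_{1},\Sigma_{n})+O(1)$ on $\Sigma_{n}$. Again by the maximum principle, $u$ is proper and
\begin{equation}\label{massu}
m(r):=\mu\{u<r\}\sim vr,\qquad\text{while}\qquad\int_{\{u<r\}}|\nabla u|^{2}d\mu=r.
\end{equation}
Since $u$ is proper, $\Omega$ is parabolic, and bounded harmonic functions obey the maximum principle in $\Omega$ and beyond each section. By (\ref{reslow}), after keeping only every $j$-th section, we may assume that
\begin{equation}\label{ordered}
\max_{\Sigma_{n-1}}u<\min_{\Sigma_{n}}u\quad\text{for all }n\geq2.
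\end{equation}

For $\lambda>0$ put $\mathcal{E}_{\lambda}(f,g)=\int_{\Omega}(\nabla f\cdot\nabla g+\lambda fg)\,d\mu$ and
$$\capa_{\lambda}(\Omega)=\inf\{\mathcal{E}_{\lambda}(f,f): f\in W^{1,2}(\Omega),\ f|_{\partial\Omega}=1\}.$$
The minimizer $\varphi_{\lambda}$ satisfies $\Delta\varphi_{\lambda}=\lambda\varphi_{\lambda}$, $0<\varphi_{\lambda}\leq1$, and
\begin{equation}\label{euler}
\mathcal{E}_{\lambda}(\varphi_{\lambda},f)=a\capa_{\lambda}(\Omega)\quad\text{if }f\in W^{1,2}(\Omega)\text{ and }f|_{\partial\Omega}\equiv a.
\end{equation}

\begin{prop}\label{propcap}
If $\Omega$ is regular with density $v$, then
$$\lambda\int_{\Omega}\varphi_{\lambda}\,d\mu=\capa_{\lambda}(\Omega)\sim\sqrt{v\lambda}\quad\text{as }\lambda\to0.$$
\end{prop}

\begin{proof}
Write $\varphi=\varphi_{\lambda}$ and $\kappa=\sqrt{v\lambda}$. The identity follows from (\ref{euler}) with $f=(1-u/r)_{+}$ and $r\to\infty$. By (\ref{massu}), the test function $e^{-\kappa u}$ gives $\capa_{\lambda}(\Omega)\leq(1+o(1))\kappa$.

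For the lower bound, (\ref{euler}) with $f=e^{-\kappa u}$ and Green's formula yield
$$\capa_{\lambda}(\Omega)=\kappa+\int_{\Omega}\varphi\,e^{-\kappa u}\left(\lambda-\kappa^{2}|\nabla u|^{2}\right)d\mu.$$
The function $F(r)=\max_{\{u=r\}}\varphi$ is non-increasing by the maximum principle. Since $\varphi\leq F(u)$, we obtain from (\ref{massu})
\begin{equation}\label{twoterms}
\capa_{\lambda}(\Omega)\geq\kappa+\lambda\int_{0}^{\infty}F(r)e^{-\kappa r}\,d(m(r)-vr)-\lambda\int_{\Omega}(F(u)-\varphi)e^{-\kappa u}d\mu.
\end{equation}
It remains to show that both integrals are $o(1/\kappa)$. For any $\delta>0$ we have $|m(r)-vr|\leq\delta r+C_{\delta}$. As $F(r)e^{-\kappa r}$ is decreasing, integration by parts bounds the modulus of the first integral by $\delta/\kappa+C_{\delta}$.

Let $W_{n}$ be the region between $\Sigma_{n}$ and $\Sigma_{n+1}$, so that $\mu(W_{n})=o(n)$. Because of the factor $e^{-\kappa u}$, for the second integral it suffices to prove that, for each fixed $A$,
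\begin{equation}\label{flat}
\sum_{2\leq n\leq A/\kappa}\int_{W_{n}}(F(u)-\varphi)\,d\mu=o(1/\kappa).
\end{equation}
Applying (\ref{euler}) to $f=\min((\varphi-a)_{+},b-a)$, $0\leq a<b\leq1$, we see that $\varphi$ satisfies the hypotheses of Lemma \ref{lemgrad} with $L=C\kappa$. Let $c_{n}$ be the minimum of $\varphi$ over the thick part of $W_{n}$. By (\ref{ordered}), a level set of $u$ that meets $W_{n}$ lies beyond $\Sigma_{n-1}$. Hence, by Lemmas \ref{lemchain} and \ref{lemgrad}, we have in $W_{n}$
$$F(u)\leq\max_{\Sigma_{n-1}}\varphi\leq c_{n}+C\kappa\left(\mu(W_{n-1}\cup W_{n})+1\right)=c_{n}+o(1),$$
uniformly for $n\leq A/\kappa$. In $W_{n}$ the function $(c_{n}-\varphi)_{+}$ vanishes outside the tubes, so (\ref{tube}) gives
$$\sum_{n}\int_{W_{n}}(c_{n}-\varphi)_{+}^{2}\,d\mu\leq\capa_{\lambda}(\Omega)\leq C\kappa.$$
The regions in (\ref{flat}) have total volume $O(1/\kappa)$, and (\ref{flat}) follows by the Cauchy--Schwarz inequality.
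\end{proof}

\subsection{Green function and heat kernel}

Assume now that each $\Omega_{i}$ is regular with density $v_{i}$, with sections $\Sigma_{n}^{i}$ and harmonic function $u_{i}$. Put $\bS_{n}=\bigcup_{i}\Sigma_{n}^{i}$, and let $U_{n}$ be the component of $M\setminus\bS_{n}$ that contains $M_{0}$.

If $\Lambda=\Sp$, then $M_{0}$ is compact and $M$ is parabolic. If $\Lambda\neq\Sp$, then $M$ has a Green function $G$. On a flaring end both the injectivity radius and the bottom of the Dirichlet spectrum are positive. Consequently,
\begin{equation}\label{flare}
G(o,\cdot)\in L^{2}(M_{0}),\quad\text{and }G(o,\cdot)\to0\text{ at infinity in }M_{0}.
\end{equation}

\begin{lemma}\label{lemgreen}
Let $\Lambda\neq\Sp$.
\begin{enumerate}
\item As $z\to\infty$ in $\Omega_{i}$, $G(\cdot,z)$ converges locally uniformly to a positive harmonic function $h_{i}$. We have $c\leq h_{i}-u_{i}\leq C$ in $\Omega_{i}$, and $h_{i}\leq C\min(1,G(o,\cdot))$ outside $\Omega_{i}$. In particular, $h=\sum_{i}h_{i}$ satisfies $h\simeq n$ on $\bS_{n}$ and $h\leq Cn$ in $U_{n}$.
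\item If $z\in\bS_{n}$, $n\geq2$, then $G(z,\cdot)\leq Cn$ outside $B(z,\epsilon)$ and $G(z,\cdot)\leq CG(o,\cdot)$ in $M_{0}$.
\item Every non-negative harmonic function on $M$ that tends to $0$ in the flaring ends has the form $\sum_{i}c_{i}h_{i}$ with $c_{i}\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Away from $x$, the function $G(x,\cdot)$ is bounded and has finite energy. Hence its oscillation on $\Sigma_{n}^{i}$ tends to $0$. By the maximum principle it has a positive limit in $\Omega_{i}$, and the Harnack inequality makes the convergence locally uniform in $x$. For $z$ far out in $\Omega_{i}$ we have $G(z,\cdot)\leq C\min(1,G(o,\cdot))$ on $\partial\Omega_{i}$ and therefore, by the minimality of $G$, everywhere outside $\Omega_{i}$. This bound passes to $h_{i}$.

For a regular value $r$ of $u_{i}$, the distribution $\omega_{r}=-\Delta\min(u_{i},r)$ in $\Omega_{i}$ is a probability measure on $\{u_{i}=r\}$. The difference $G\omega_{r}-\min(u_{i},r)$ is bounded and harmonic in $\Omega_{i}$, so it lies between the extrema of $G\omega_{r}$ on $\partial\Omega_{i}$. Since $G\omega_{r}\to h_{i}$ as $r\to\infty$, we get $c\leq h_{i}-u_{i}\leq C$.

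(2) The second bound was obtained above. Let $z\in\Sigma_{n}^{i}$. The function $G(z,\cdot)$ satisfies (\ref{levels}) with $L=1$ and is bounded on $\Sigma_{1}^{i}$ uniformly in $z$. Follow a chain from Lemma \ref{lemchain} from $\Sigma_{1}^{i}$ towards $z$ until its centres enter $B(z,2\epsilon)$. Lemma \ref{lemgrad} and the Harnack inequality give $G(z,\cdot)\leq Cn$ on $\partial B(z,\epsilon)$, and hence outside this ball.

(3) Subtract from the function the largest possible multiple of $h_{1}$, then of $h_{2}$, and so on. The remainder $w\geq0$ dominates no positive multiple of any $h_{i}$. Suppose that $w(z_{n})\geq\delta n$, with $\delta>0$ and $z_{n}\in\Sigma_{n}^{i}$, for infinitely many $n$. Then (2) and the Harnack inequality give $w\geq c\delta\,G(z_{n},\cdot)$ outside $B(z_{n},\epsilon)$, whence $w\geq c\delta h_{i}$, a contradiction. Thus $w=o(h)$ on $\bS_{n}$, and $w=0$ by the maximum principle in $U_{n}$.
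\end{proof}

\begin{thm}\label{thmheat}
Assume that the degenerate ends of $M$ are regular with densities $v_{1},\dots,v_{k}$. Then, as $t\to\infty$, locally uniformly in $x,y\in M$,
$$p_{t}(x,y)\sim\begin{cases}
\Big(\sqrt{\pi}\sum_{i}\sqrt{v_{i}}\Big)^{-1}t^{-1/2},&\text{if }\Lambda=\Sp,\\[2mm]
\dfrac{1}{2\sqrt{\pi}}\sum_{i}\sqrt{v_{i}}\,h_{i}(x)h_{i}(y)\,t^{-3/2},&\text{if }\Lambda\neq\Sp.
\end{cases}$$
\end{thm}

\begin{proof}
Let $f\in C_{0}^{\infty}(M)$ be non-negative and non-zero. Put $q(t)=\langle e^{t\Delta}f,f\rangle$, which is decreasing, and $G_{\lambda}=(\lambda-\Delta)^{-1}$. We may shrink the ends so that they miss the support of $f$. Then, in $\Omega_{i}$, the ratio $G_{\lambda}f/\varphi_{\lambda}$ lies between the extrema of $G_{\lambda}f$ on $\partial\Omega_{i}$.

\textbf{Case 1}. Let $\Lambda=\Sp$. As $M$ is parabolic, $G_{\lambda}f(o)\to\infty$ when $\lambda\to0$. By the Harnack inequality the functions $G_{\lambda}f/G_{\lambda}f(o)$ form a normal family. Their limits are positive and harmonic, hence equal to $1$. Proposition \ref{propcap} gives
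$$\langle f,1\rangle=\lambda\int_{M}G_{\lambda}f\,d\mu\sim G_{\lambda}f(o)\sum_{i}\sqrt{v_{i}\lambda},$$
so that
$$\int_{0}^{\infty}e^{-\lambda t}q(t)\,dt=\langle G_{\lambda}f,f\rangle\sim\frac{\langle f,1\rangle^{2}}{\sum_{i}\sqrt{v_{i}\lambda}}.$$
By Karamata's theorem and the monotone density theorem \cite[Section 1.7]{BGT}, we obtain $q(t)\sim\langle f,1\rangle^{2}/\sum_{i}\sqrt{\pi v_{i}t}$.

\textbf{Case 2}. Let $\Lambda\neq\Sp$ and $\delta>0$. Shrink $\Omega_{i}$ so that $Gf/\langle f,h_{i}\rangle$ lies within $\delta$ of $1$ in $\overline{\Omega}_{i}$. Since $G_{\lambda}f\to Gf$ uniformly on $\partial\Omega_{i}$, we have for small $\lambda$
\begin{equation}\label{sandwich}
(1-2\delta)\langle f,h_{i}\rangle\varphi_{\lambda}\leq G_{\lambda}f\leq(1+2\delta)\langle f,h_{i}\rangle\varphi_{\lambda}\quad\text{in }\Omega_{i}.
\end{equation}
By (\ref{flare}), $Gf$ is square integrable outside these ends. As $\delta$ is arbitrary, the resolvent identity and Proposition \ref{propcap} give
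$$\int_{0}^{\infty}(1-e^{-\lambda t})q(t)\,dt=\lambda\langle Gf,G_{\lambda}f\rangle\sim A\sqrt{\lambda},\qquad A=\sum_{i}\sqrt{v_{i}}\langle f,h_{i}\rangle^{2}.$$
The left-hand side is $\lambda$ times the Laplace transform of $\int_{t}^{\infty}q$. The same two theorems yield $\int_{t}^{\infty}q\sim A(\pi t)^{-1/2}$, and then $q(t)\sim\frac{A}{2\sqrt{\pi}}t^{-3/2}$.

Let $\theta=\frac12$ in Case 1 and $\theta=\frac32$ in Case 2. By polarization, $t^{\theta}p_{t}$ converges to the asserted limit when tested against products $f(x)g(y)$. The local parabolic Harnack inequality gives $p_{t}(x,y)\leq Cq(t+1)$ on compact sets, for $t\geq1$. By interior regularity the functions $t^{\theta}p_{t}$ are locally equicontinuous, so the convergence is locally uniform.
\end{proof}

The estimate (\ref{sandwich}) remains true when $f$ is a Dirac mass. Therefore, if $\Lambda\neq\Sp$,
\begin{equation}\label{endmass}
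\lambda\int_{\Omega_{i}}G_{\lambda}(x,\cdot)\,d\mu\sim\sqrt{v_{i}\lambda}\;h_{i}(x)\quad\text{as }\lambda\to0.
\end{equation}

\section{Volume growth and resistance of typical ends}\label{sectyp}

\subsection{Setting and main theorem}

Let $S$ be a closed oriented surface of genus $g\geq2$ and $\Mod(S)$ its mapping class group. The space $\mathcal{EL}$ of ending laminations is the Gromov boundary of the curve graph of $S$ \cite{MM,Kl}. If the geodesic representatives of a sequence of simple closed curves leave through a degenerate end of a hyperbolic manifold $S\times\mathbb{R}$, then these curves converge to the ending lamination of that end. We use the following known results.

\begin{enumerate}
\item[(F1)] For distinct $\zeta^{-},\zeta^{+}\in\mathcal{EL}$ there is a unique marked hyperbolic manifold $M(\zeta^{-},\zeta^{+})\cong S\times\mathbb{R}$ with these ending laminations. It has no cusps, and it depends continuously on $(\zeta^{-},\zeta^{+})$ in the strong topology, that is, both algebraically and geometrically (see \cite{BCM}, \cite[Section 6]{LS} and \cite{Ca2}).
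\item[(F2)] Two degenerate ends $S\times(0,\infty)$ with the same ending lamination have bi-Lipschitz homeomorphic neighbourhoods of infinity. This is the bi-Lipschitz form of the ending lamination theorem; see \cite{Mi2,BCM} for incompressible ends and \cite{Bow} for arbitrary ends.
\item[(F3)] An $L$-bi-Lipschitz homeomorphism of $M(\zeta^{-},\zeta^{+})$ onto a complete hyperbolic manifold is homotopic to an isometry, by a homotopy whose tracks have length at most $C(L)$. This is Sullivan's rigidity theorem \cite{Su3}; see also \cite[Chapter 2]{Mc}.
\end{enumerate}

Let $T$ be an invertible ergodic measure preserving transformation of a probability space $(Y,\mathbb{Q})$, and let $a:Y\to\Mod(S)$ be measurable. Define $\phi_{n}(\omega)$, $n\in\mathbb{Z}$, by $\phi_{0}=1$ and $\phi_{n+1}(\omega)=\phi_{n}(\omega)a(T^{n}\omega)$. Fix a pants decomposition $P$ of $S$ and a curve $\gamma_{0}$ of $P$, and let $d_{\mathcal{P}}$ be the distance in the pants graph. We assume that
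\begin{enumerate}
\item[(H1)] $\int_{Y}d_{\mathcal{P}}(P,a(\omega)P)\,d\mathbb{Q}(\omega)<\infty$;
\item[(H2)] almost surely, $\phi_{n}(\omega)\gamma_{0}$ converges as $n\to\pm\infty$ to two distinct points $\zeta^{\pm}(\omega)\in\mathcal{EL}$.
\end{enumerate}

We first need a volume bound in terms of the pants distance. Bounds of this kind are due to Brock \cite{Br}; see also Agol \cite{Ag1}. We give a short proof of the version needed here.

\begin{lemma}\label{lemvol}
Fix a metric on $S$. Let $E\cong S\times\mathbb{R}$ be a complete hyperbolic manifold without cusps, and let $f,f':S\to E$ be smooth $L$-Lipschitz embeddings that are homotopy equivalences. If $f'$ is homotopic to $f\circ\phi$ with $\phi\in\Mod(S)$, then
$$|V(f(S),f'(S))|\leq C(S,L)\left(d_{\mathcal{P}}(P,\phi P)+1\right).$$
\end{lemma}

\begin{proof}
Write the volume form of $E$ as $d\eta$, and fix a smooth singular cycle $z$ representing $[S]$. For a map $f:S\to E$, let $I(f)$ be the integral of $\eta$ over the geodesic straightening of $f_{*}z$. If $f$ is $L$-Lipschitz, then $|I(f)-\int_{S}f^{*}\eta|\leq C(S,L)$. By Stokes' theorem it therefore suffices to estimate
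$$\|\phi\|=\sup|I(f')-I(f)|,$$
where the supremum is over all $E$, all homotopy equivalences $f$, and all $f'$ homotopic to $f\circ\phi$. Clearly $\|\phi\phi'\|\leq\|\phi\|+\|\phi'\|$. Geodesic tetrahedra have bounded volume. Hence a homotopy of $f$, or the replacement of $z$ by a fixed homologous cycle, changes $I(f)$ by an amount that is bounded independently of $E$ and $f$. In particular, $\|\phi\|<\infty$.

Let $\tau$ be a Dehn twist supported in an annulus $A$. Replace $z$ by a cycle $z_{A}+z'$, with $z_{A}$ in $A$ and $z'$ outside the interior of $A$. Then $I(f\tau^{n})-I(f)$ is the integral of $\eta$ over the straightening of the cycle $f_{*}(\tau^{n}_{*}z_{A}-z_{A})$. It consists of a number of geodesic triangles independent of $n$, and it lifts to the cover of $E$ corresponding to $\pi_{1}(A)$. This cover is an open solid torus, so $\eta$ may be replaced there by any other primitive of the volume form. There is a primitive of norm at most $\frac12$, because the field $\frac12\tanh\varrho\,\nabla\varrho$ has divergence $1$, where $\varrho$ is the distance to the core geodesic. Since geodesic triangles have area at most $\pi$, we get $\sup_{n}\|\tau^{n}\|<\infty$.

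The twists about the curves of a pants decomposition generate an abelian subgroup of finite index in its stabilizer, so $\|\cdot\|$ is bounded on each coset of such a stabilizer. Choose a finite subgraph of the pants graph that contains $P$ and an edge from each $\Mod(S)$-orbit. A path of length $n$ from $P$ to $\phi P$ expresses $\phi$ as a product of $n+1$ elements, each of which maps some vertex of this subgraph into the subgraph. These elements lie in finitely many cosets of stabilizers, whence $\|\phi\|\leq C(n+1)$.
\end{proof}

\begin{thm}\label{thmtypical}
Assume \textup{(H1)} and \textup{(H2)}. Then there is a constant $v\in(0,\infty)$ such that, for almost every $\omega$, every degenerate end with ending lamination $\zeta^{+}(\omega)$ is regular with density $v$.
\end{thm}

\begin{proof}
Put $M_{\omega}=M(\zeta^{-}(\omega),\zeta^{+}(\omega))$. Since $\zeta^{\pm}(T^{n}\omega)=\phi_{n}^{-1}\zeta^{\pm}(\omega)$, the manifold $M_{T^{n}\omega}$ is $M_{\omega}$ with its marking changed by $\phi_{n}$. The conclusion does not depend on the marking. We may therefore replace $T$ by the first return map to any set of positive measure, and $a$ by the corresponding product. This preserves ergodicity, (H2) and, by Kac's formula, (H1).

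\textbf{Step 1}. We construct a stationary sequence of sections. Take a pair in the support of the law of $(\zeta^{-},\zeta^{+})$ and a smooth level surface in the corresponding manifold. By (F1), this surface deforms continuously with the holonomy and stays embedded for all nearby pairs. Among these pairs choose a compact set $\mathcal{K}$ of positive probability, and pass to the first return to $\mathcal{K}$. Each $M_{T^{n}\omega}$ now carries a distinguished surface. We thus obtain $D$-sections $\Sigma_{n}$, $n\in\mathbb{Z}$, of $M_{\omega}$, with $D$ not random. They are the images of uniformly Lipschitz embeddings homotopic to the marking composed with $\phi_{n}$. By (F1), the volumes and resistances between them are measurable in $\omega$. The compactness of $\mathcal{K}$ and (F1) also imply the following.
\begin{enumerate}
\item[(K)] For each $A$ there is $A'$ such that the $A$-neighbourhood of any $\Sigma_{n}$ lies in a region which is bounded by two sections and has diameter at most $A'$.
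\end{enumerate}

The closed geodesic in the class $\phi_{n}\gamma_{0}$ has bounded length and lies at bounded distance from $\Sigma_{n}$. Only finitely many such geodesics meet a given compact set. By (H2), $\Sigma_{n}$ therefore leaves through the positive end as $n\to+\infty$ and through the negative end as $n\to-\infty$. Both ends have infinite volume, so
$$B_{n}(\omega):=V(\Sigma_{0},\Sigma_{n})\to\pm\infty\quad\text{as }n\to\pm\infty.$$
We have $B_{n+m}=B_{n}+B_{m}\circ T^{n}$, and $B_{1}$ is integrable by Lemma \ref{lemvol} and (H1).

The event $\{B_{-j}<0\text{ for all }j\geq1\}$ has positive probability, since it contains $T^{n}\omega$ when $n$ is the least maximizer of $B_{n}(\omega)$ over $n\leq0$. After passing to the first return to this event we have $B_{1}>0$. After passing further to the first return to $\{B_{1}>\delta\}$, with $\delta>0$ small, we have $B_{1}>\delta$ almost surely. By (K), the volume between two of our sections at distance less than $1$ is bounded. Hence there is $m_{0}$ such that $\Sigma_{n}<\Sigma_{n+m}$ and $d(\Sigma_{n},\Sigma_{n+m})\geq1$ whenever $m\geq m_{0}$.

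\textbf{Step 2}. By Birkhoff's theorem, $B_{n}/n$ converges almost surely to a constant $\beta\geq\delta$. By (\ref{additive}) and (\ref{resvol}), the sequence $\Res(\Sigma_{0},\Sigma_{n})+C$ is subadditive and integrable. By Kingman's theorem, $\Res(\Sigma_{0},\Sigma_{n})/n$ converges almost surely to a finite constant $\alpha$, which is positive by (\ref{reslow}). Thus the positive end of $M_{\omega}$ is regular with density $v=\beta/\alpha$.

\textbf{Step 3}. Fix $\omega$ for which the above limits exist and Birkhoff's theorem holds for all the functions $(B_{m}+1)1_{\{B_{m}>A\}}$ with $m,A\in\mathbb{N}$. Let $\Omega$ be any degenerate end with lamination $\zeta^{+}(\omega)$. By (F2) there is an $L$-bi-Lipschitz homeomorphism $F$ from a neighbourhood of the positive end of $M_{\omega}$ onto a neighbourhood of infinity in $\Omega$. For $n\geq n_{0}$, the surfaces $\Sigma'_{n}=F(\Sigma_{n})$ are $D'$-sections of $\Omega$, for some $D'$. Along a suitable arithmetic progression they are increasing and at mutual distances at least $1$. It remains to show that they have the same growth rates $\alpha$ and $\beta$. For this we use a geometric limit argument, in the spirit of McMullen's inflexibility \cite{Mc}.

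Let $Q$ denote $V$ or $\Res$. We claim that there is $C_{*}$, independent of $m\geq m_{0}$ and $A$, such that
\begin{equation}\label{transfer}
|Q(\Sigma'_{n},\Sigma'_{n+m})-Q(\Sigma_{n},\Sigma_{n+m})|\leq C_{*}\quad\text{if }B_{m}(T^{n}\omega)\leq A\text{ and }n\geq n(m,A).
\end{equation}
It suffices to prove this along a subsequence of any given sequence of such indices $n\to\infty$. We may assume that $M_{\omega}$, based on $\Sigma_{n}$, converges geometrically to the manifold of a pair in $\mathcal{K}$. We may also assume that $\Omega$, based on $\Sigma'_{n}$, converges to a complete hyperbolic manifold, and that $F$ converges to an $L$-bi-Lipschitz homeomorphism between the two limits. By Lemma \ref{lemchain} and (K), the region $W$ between $\Sigma_{n}$ and $\Sigma_{n+m}$ has diameter bounded in terms of $A$. Therefore (F3) provides, for large $n$, a $(1+o(1))$-bi-Lipschitz embedding $\iota$ of the unit neighbourhood of $W$ into $\Omega$. It respects the order of sections and is homotopic to $F$ with tracks of length at most $C(L)+1$. Thus
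$$Q(\iota\Sigma_{n},\iota\Sigma_{n+m})=Q(\Sigma_{n},\Sigma_{n+m})+o(1).$$
Let $j=n$ or $j=n+m$. A point that lies on different sides of the sections $\iota\Sigma_{j}$ and $\Sigma'_{j}$ is covered by the homotopy between them, and so belongs to a ball whose radius depends only on $D$ and $L$. Hence $|V(\iota\Sigma_{j},\Sigma'_{j})|\leq C(D,L)$, and by (\ref{resvol}) the same is true for the resistance. Now (\ref{transfer}) follows from the additivity of $V$ and from (\ref{additive}).

Cut $[n_{0},n]$ into blocks of length $m$; the incomplete last block contributes $o(n)$. To a block $[j,j+m]$ with $B_{m}(T^{j}\omega)\leq A$ we apply (\ref{transfer}). For any other block, both terms in (\ref{transfer}) are at most $C(B_{m}(T^{j}\omega)+1)$, by (\ref{resvol}). Using (\ref{additive}) once more, we obtain
$$\limsup_{n\to\infty}\frac1n\left|Q(\Sigma'_{n_{0}},\Sigma'_{n})-Q(\Sigma_{n_{0}},\Sigma_{n})\right|\leq\frac{C}{m}+C\int_{\{B_{m}>A\}}(B_{m}+1)\,d\mathbb{Q}.$$
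Letting $A\to\infty$ and then $m\to\infty$ completes the proof.
\end{proof}

\subsection{Lebesgue measure and other examples}

\begin{cor}\label{corleb}
For each $g\geq2$ there is $v(g)\in(0,\infty)$ such that, for Lebesgue almost every projective measured lamination $\zeta$ on $S$, every degenerate end whose ending lamination is the support of $\zeta$ is regular with density $v(g)$.
\end{cor}

\begin{proof}
Let $Y$ be the moduli space of unit area quadratic differentials with the normalized Masur--Veech measure. The time one map $T$ of the Teichm\"uller flow is ergodic, since the flow is mixing \cite{Ma,Ve}. There are finitely many topological types of pants decompositions. Hence we can choose, measurably in $\omega\in Y$, a marked representative $\widetilde{\omega}$ whose shortest pants decomposition lies at bounded distance from $P$. Choose $a(\omega)$ so that the time one image of $\widetilde{\omega}$ is $a(\omega)\widetilde{T\omega}$.

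In unit time the shortest pants decomposition moves by a bounded distance in the pants graph \cite{Br}, which gives (H1). Almost surely, the horizontal and vertical foliations of $\widetilde{\omega}$ define distinct points of $\mathcal{EL}$, and the short curves along the Teichm\"uller geodesic converge to them \cite{MM,Kl}. This gives (H2). The Masur--Veech measure is locally equivalent to the product of the Lebesgue measures on the two foliations and on time. As the conclusion of Theorem \ref{thmtypical} is invariant under $\Mod(S)$, the claim follows from Fubini's theorem.
\end{proof}

\begin{example}
Let $\phi_{n}$ be a random walk with a finitely supported symmetric law whose support generates $\Mod(S)$. Then (H1) is trivial. Also (H2) holds, because the forward and backward limits exist, are independent, and have non-atomic laws \cite{MT}. Hence Corollary \ref{corleb} remains true for the harmonic measure, with a constant depending on the law.
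\end{example}

\begin{example}
Let $Y$ be a point and let $a$ be pseudo-Anosov. Let $M_{a}$ be the mapping torus and $\vartheta$ the harmonic $1$-form on $M_{a}$ dual to the fibre. On the cyclic cover, a primitive of $\vartheta/\|\vartheta\|_{2}^{2}$ has unit flux and increases by $\|\vartheta\|_{2}^{-2}$ over one period. Therefore every end whose lamination is the attracting lamination of $a$ is regular with density $v=\mu(M_{a})\|\vartheta\|_{2}^{2}$.
\end{example}

\section{Orbit counting and limit sets}\label{secapp}

\textbf{Assumption:} Throughout this section the degenerate ends of $M$ are regular with densities $v_{1},\dots,v_{k}$. By Corollary \ref{corleb}, this is the case for almost every choice of ending laminations.

We use the ball model with centre $o$ and the Poisson kernel $P(x,\xi)=(1-|x|^{2})^{2}|x-\xi|^{-4}$. A finite measure on $\Sp$ is \emph{conformal} of dimension $2$ if and only if its Poisson integral is $\Gamma$-invariant. If $\Lambda\neq\Sp$, let $\nu_{i}$ be the measure with Poisson integral $h_{i}$. By Lemma \ref{lemgreen}, the measures $\nu_{i}$ are supported on $\Lambda$, and every conformal measure of dimension $2$ on $\Lambda$ is a combination of them.

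\subsection{Counting and equidistribution}

Define an exponent $\theta$ and a measure $\mathbf{m}$ on $\Sp\times\Sp$ by
$$\theta=\tfrac12,\quad\mathbf{m}=\frac{\sigma\otimes\sigma}{\sum_{i}\sqrt{v_{i}}}\quad\text{if }\Lambda=\Sp,\qquad\quad
\theta=\tfrac32,\quad\mathbf{m}=\sum_{i}\sqrt{v_{i}}\,\nu_{i}\otimes\nu_{i}\quad\text{if }\Lambda\neq\Sp,$$
and put $K(x,y)=\int P(x,\xi)P(y,\eta)\,d\mathbf{m}(\xi,\eta)$. The passage from $p_{t}$ to $N$ in the next proof is the spectral comparison of Boulanger \cite{Bo2}, who treated the case $x=y$; see also \cite{LP,X}.

\begin{thm}\label{thmcount}
For all $x,y\in\HH$ we have, as $r\to\infty$,
\begin{equation}\label{count}
N(x,y,r)\sim\sqrt{\pi/2}\;K(x,y)\,e^{2r}r^{-\theta}.
\end{equation}
Moreover, in the sense of weak convergence on the product of two closed balls,
\begin{equation}\label{equi}
r^{\theta}e^{-2r}\sum_{d(o,\gamma o)\leq r}\delta_{\gamma o}\otimes\delta_{\gamma^{-1}o}\longrightarrow\sqrt{\pi/2}\;\mathbf{m}.
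\end{equation}
\end{thm}

\begin{proof}
The operator on $L^{2}(M)$ with kernel $N(x,y,r)$ is $k_{r}(-\Delta)$, where $k_{r}$ is the Selberg transform
$$k_{r}(\lambda)=4\pi\int_{0}^{r}\frac{\sinh(s\varrho)}{s}\sinh\varrho\,d\varrho,\qquad s=\sqrt{1-\lambda}.$$
For $\lambda\leq\frac12$ we have $k_{r}(\lambda)=\frac{\pi}{s(1+s)}e^{(1+s)r}+O(e^{r})$ and $0\leq1-\frac{\lambda}{2}-s\leq C\lambda^{2}$. For $\lambda\geq\frac12$ we have $|k_{r}(\lambda)|\leq k_{r}(\frac12)$. Hence, for all $\lambda\geq0$ and $r\geq1$,
$$\left|\tfrac{2}{\pi}e^{-2r}k_{r}(\lambda)-e^{-\lambda r/2}\right|\leq Cr^{-1}e^{-\lambda r/4}+Ce^{-r/4}.$$
By the spectral theorem and Theorem \ref{thmheat}, for $f,g\in C_{0}^{\infty}(M)$,
$$\langle k_{r}(-\Delta)f,g\rangle=\tfrac{\pi}{2}e^{2r}\left(\langle e^{r\Delta/2}f,g\rangle+O(r^{-1-\theta})\right).$$
Take for $f,g$ probability densities supported in $B(x,\delta)$ and $B(y,\delta)$. The left-hand side then lies between $N(x,y,r-2\delta)$ and $N(x,y,r+2\delta)$. Applying Theorem \ref{thmheat} and letting $\delta\to0$, we obtain (\ref{count}).

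Let $\Pi_{r}$ be the measure that gives mass $r^{\theta}e^{-2r}$ to each triple $(\gamma o,\gamma^{-1}o,e^{d(o,\gamma o)-r})$, $\gamma\in\Gamma$. By (\ref{count}) these measures are locally bounded, and any limit point $\Pi$ is carried by $\Sp\times\Sp\times(0,\infty)$. To prove (\ref{equi}), it suffices to show that $\Pi$ equals $\Pi_{*}=\sqrt{\pi/2}\,\mathbf{m}\otimes d(s^{2})$.

Pass to the hyperboloid model, where $\cosh d(x,y)=[x,y]$ is the Lorentz product, and identify $\xi\in\Sp$ with the null vector normalized by $[o,\xi]=1$. Then $P(x,\xi)=[x,\xi]^{-2}$. If $\gamma o\to\xi$ and $\gamma^{-1}o\to\eta$, then $e^{d(x,\gamma y)-d(o,\gamma o)}\to[x,\xi][y,\eta]$. Therefore (\ref{count}) says that $\Pi$ and $\Pi_{*}$ have the same image under
$$(\xi,\eta,s)\mapsto s[x,\xi][y,\eta]$$
for all $x,y$. The images of a measure on the light cone under all the functions $[x,\cdot]$ determine its Laplace transform on the open cone of timelike vectors. If this transform is finite, as it is here, it determines the measure. It follows that, for each $y$, the vector $s[y,\eta]\xi$ has the same distribution under $\Pi$ and $\Pi_{*}$. Thus, for each Borel set $A\subset\Sp$ and each $y$, the number $s[y,\eta]$ has the same distribution under the restrictions of $\Pi$ and $\Pi_{*}$ to $\{\xi\in A\}$. By the same principle this is true for the vector $s\eta$, which means that $\Pi=\Pi_{*}$.
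\end{proof}

\subsection{Neighbourhoods of the limit set}

\begin{thm}\label{thmarea}
Let $\Lambda\neq\Sp$. Then, weakly as $s\to0$,
$$\sqrt{\log(1/s)}\;\sigma|_{\Lambda_{s}}\longrightarrow\sqrt{2/\pi}\,\sum_{i}\sqrt{v_{i}}\,\nu_{i}.$$
\end{thm}

\begin{proof}
Fix $x\in\HH$ and put $b=\sum_{i}\sqrt{v_{i}}h_{i}(x)$. Let $H$ be a closed metric neighbourhood of the convex hull of $\Lambda$ that has radius at least $1$ and contains $x$. Let $Z_{r}$ be the set of those $\xi\in\Sp$ for which the point at distance $r$ on the ray from $x$ to $\xi$ lies in $H$. By convexity, $Z_{r}$ decreases with $r$, and $\Lambda_{ce^{-r}}\subset Z_{r}\subset\Lambda_{Ce^{-r}}$ for large $r$. Put $A(r)=\int_{Z_{r}}P(x,\xi)\,d\sigma(\xi)$, which is the visual measure of $Z_{r}$ seen from $x$.

The set $H/\Gamma$ differs from $\bigcup_{i}\Omega_{i}$ by a precompact set, and the resolvent kernel of $\HH$ at distance $r$ is $e^{-r\sqrt{1+\lambda}}/(4\pi\sinh r)$. Unfolding (\ref{endmass}), we obtain
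$$\lambda\int_{0}^{\infty}e^{-r\sqrt{1+\lambda}}A(r)\sinh r\,dr\sim b\sqrt{\lambda}.$$
In terms of $\tau=\sqrt{1+\lambda}-1\sim\lambda/2$, this says that $\int_{0}^{\infty}e^{-\tau r}A(r)\,dr\sim b\sqrt{2/\tau}$. Since $A$ is monotone, $A(r)\sim b\sqrt{2/(\pi r)}$. Hence the Poisson integrals of the measures in the statement converge at every $x$ to the Poisson integral of the asserted limit. This implies weak convergence.
\end{proof}\subsection{Hausdorff measure}

Let $\Lambda\neq\Sp$, and put $h=\sum_{i}h_{i}$, $\nu=\sum_{i}\nu_{i}$ and $\psi(t)=\sqrt{t\log\log t}$. Then the gauge (\ref{gauge}) is $\Phi(s)=s^{2}\psi(\log\frac1s)$. The idea of relating $\mathcal{H}^{\Phi}$ to a law of the iterated logarithm for $h$ comes from \cite{Su2,BJ2}. In the absence of bounded geometry we derive this law from estimates of hitting times.

Let $X_{t}$ be the diffusion generated by $\Delta$, on $\HH$ or on $M$. Denote its law by $\PP_{z}$ and that of its $h$-transform by $\PP^{h}_{z}$; the starting point is omitted if it is $o$. Let $\tau_{n}$ be the first hitting time of $\bS_{n}$.

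\begin{lemma}\label{lemhit}
Let $n$ be large.
\begin{enumerate}
\item If $z=o$, or $z\in\bS_{m}$ with $2\leq m\leq n$, then $\EE^{h}_{z}\tau_{n}\leq Cn^{2}$.
\item If $z\in\bS_{n}$ and $1\leq q\leq n$, then $e^{-Cq}\leq\EE^{h}_{z}\exp(-q^{2}\tau_{3n}/n^{2})\leq Ce^{-q/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\EE^{h}_{z}\tau_{n}\leq h(z)^{-1}\int_{U_{n}}G(z,\cdot)h\,d\mu$. By Lemma \ref{lemgreen} and (\ref{flare}), the integral over $M_{0}$ is bounded. Since $\mu(U_{n}\setminus M_{0})\leq Cn$, the same lemma bounds the rest of the integral by $Ch(z)n^{2}$.

(2) Put $\lambda=q^{2}/n^{2}\leq1$. Since $h\simeq n$ on $\bS_{n}\cup\bS_{3n}$, it suffices to prove the bounds for $w(z)=\EE_{z}e^{-\lambda\tau_{3n}}$. This function solves $\Delta w=\lambda w$ in $U_{3n}$. Extended by $1$, it satisfies $\Delta w\leq\lambda w$ weakly in $M$. Testing this inequality with $\chi^{2}/w$, where $\chi$ is a cutoff function, we get
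$$\int\chi^{2}|\nabla\log w|^{2}d\mu\leq4\int|\nabla\chi|^{2}d\mu+2\lambda\int\chi^{2}d\mu.$$
Let $z\in\Sigma_{n}^{i}$. Choose $\chi$ equal to $1$ on the unit neighbourhood of the region between $\Sigma_{n}^{i}$ and $\Sigma_{3n+1}^{i}$, and decreasing linearly to $0$ over the distance $n/2$. Its support has volume at most $Cn$, so the right-hand side is at most $Cq^{2}/n$. By Lemma \ref{lemchain}, $z$ is joined to $\Sigma_{3n+1}^{i}$ by a chain of at most $Cn$ balls. By the local Poincar\'e inequality and the Cauchy--Schwarz inequality, the means of $\log w$ over the first and the last ball differ by at most $C\sqrt{n}\sqrt{q^{2}/n}=Cq$. On the last ball $w=1$, so the Harnack inequality in the first one gives $w(z)\geq e^{-Cq}$.

For the upper bound, define in $U_{3n}$ the functions $\varrho=\min(d(\cdot,\bS_{3n}),n)$ and $\eta=e^{\sqrt{\lambda}\varrho/2}-1$. Note that $\eta=e^{q/2}-1$ in $U_{2n}$. Testing the equation with $\eta^{2}w$ and using $w\leq1$, we obtain
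$$\lambda\int\eta^{2}w^{2}d\mu\leq\int|\nabla\eta|^{2}w^{2}d\mu\leq\frac{\lambda}{2}\int\eta^{2}w^{2}d\mu+\frac{\lambda}{2}\mu(U_{3n}\setminus U_{2n}).$$
Hence $\int_{U_{2n}}w^{2}d\mu\leq Cne^{-q}$. By the maximum principle, each $\bS_{j}$ with $n\leq j<2n$ contains a point where $w\geq w(z)$. The Harnack inequality near these $n$ points gives $\int_{U_{2n}}w^{2}d\mu\geq cnw(z)^{2}$, and the claim follows.
\end{proof}

For $\xi\in\Sp$ let $\xi_{r}$ be the point at distance $r$ on the ray from $o$ to $\xi$. Let $\PP^{\xi}$ be the law of the diffusion on $\HH$ conditioned to converge to $\xi$, so that $\PP=\int\PP^{\xi}d\sigma(\xi)$ and $h(o)\PP^{h}=\int\PP^{\xi}d\nu(\xi)$. We need two standard facts.
\begin{enumerate}
\item[(B1)] The $\PP^{\xi}$-probability of hitting $B(\xi_{r},1)$ is bounded below uniformly in $r$.
\item[(B2)] $\PP^{\xi}$-almost surely, for all large $t$, we have $d(o,X_{t})\geq t$, and $d(X_{s},\xi_{r})\leq1$ for some $s\in[t,2t]$ and some $r\in[t,5t]$.
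\end{enumerate}
Indeed, the $\PP$-probability of hitting $B(\xi_{r},1)$ is comparable to $e^{-2r}$, while $P(\cdot,\xi)\simeq e^{2r}$ in this ball, which gives (B1). For (B2), use half-space coordinates $(x,y)\in\mathbb{R}^{2}\times(0,\infty)$ with $o=(0,1)$ and $\xi=\infty$. Then $\log y$ is a Brownian motion with drift $2$, and $x/y$ is a positive recurrent diffusion, to which the ergodic theorem applies.

\begin{thm}\label{thmhaus}
Let $\Lambda\neq\Sp$. Then $\mathcal{H}^{\Phi}|_{\Lambda}=\sum_{i}c_{i}\nu_{i}$ with constants $c_{i}\in(0,\infty)$. In particular, $0<\mathcal{H}^{\Phi}(\Lambda)<\infty$.
\end{thm}

\begin{proof}
Since $\Phi(cs)/\Phi(s)\to c^{2}$ as $s\to0$, the measure $\mathcal{H}^{\Phi}|_{\Lambda}$ is conformal of dimension $2$ as soon as it is finite. By Lemma \ref{lemgreen} it therefore suffices to prove that $\mathcal{H}^{\Phi}|_{\Lambda}\simeq\nu$. The formula for the Poisson kernel gives
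$$ce^{2r}\nu(B(\xi,e^{-r}))\leq h(\xi_{r})\leq C+C\sum_{0\leq j\leq r}e^{-2j}e^{2(r-j)}\nu(B(\xi,e^{j-r})).$$
Hence $\limsup_{s\to0}\nu(B(\xi,s))/\Phi(s)$ is comparable to
$$\Theta(\xi)=\limsup_{r\to\infty}h(\xi_{r})/\psi(r).$$
By the density theorem of Rogers and Taylor \cite{RT}, we have $\nu\leq C\mathcal{H}^{\Phi}$ on any Borel set where $\Theta$ is bounded, and $\mathcal{H}^{\Phi}\leq C\nu$ on any Borel set where $\Theta$ is bounded away from zero. Thus we must show that $\Theta\leq C$ holds $\nu$-almost everywhere, and that $\Theta\geq c_{0}>0$ holds $\mathcal{H}^{\Phi}$-almost everywhere on $\Lambda$.

\textbf{Step 1}. We prove the upper bound. Lemma \ref{lemhit}(2) with $n=3^{j}$ and $q=8\log j$ gives
$$\PP^{h}\left(\tau_{3n}\leq n^{2}/(4q)\right)\leq Ce^{-q/4}=Cj^{-2}.$$
Since $h\leq Cn$ in $U_{n}$, the Borel--Cantelli lemma shows that $\PP^{h}$-almost surely $h(X_{t})\leq C\psi(t)$ for large $t$. By (B2), for $\nu$-almost every $\xi$ we have $\PP^{\xi}$-almost surely $h(X_{t})\leq C\psi(d(o,X_{t}))$ for large $t$. By (B1), for any sequence $r_{j}\to\infty$ the path hits infinitely many of the balls $B(\xi_{r_{j}},1)$ with positive probability. The Harnack inequality now gives $\Theta(\xi)\leq C$.

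\textbf{Step 2}. We show that $h(X_{t})$ is very likely to stay of order $\psi(t)$ during some interval $[t,2t]$. Put $n_{j}=3^{j^{2}}$, let $J$ be large, and write $n_{*}=n_{J}$. We claim that there is $c_{1}>0$ such that, with $\PP^{h}$-probability at least $1-J^{-2}$,
\begin{equation}\label{excursion}
\min_{s\in[t,2t]}h(X_{s})\geq c_{1}\psi(t)\quad\text{for some }t\text{ with }J\leq t\leq\min(n_{*}^{2},\tau_{n_{*}}/2).
\end{equation}

Let $J/2\leq j<J$, let $q\leq\log J$ be a power of $3$, and put $\lambda=q^{2}/n_{j}^{2}$. For $z\in\bS_{n_{j-1}}$, Lemma \ref{lemhit}(1) and Jensen's inequality give $\EE^{h}_{z}\exp(-\lambda\tau_{n_{j}/q})\geq c$. From $\bS_{n_{j}/q}$ to $\bS_{n_{j}}$ we apply Lemma \ref{lemhit}(2) successively, with the parameters $1,3,\dots,q/3$. This yields $\EE^{h}_{z}\exp(-\lambda\tau_{n_{j}})\geq e^{-C_{2}q}$ for a constant $C_{2}\geq1$. Setting $t_{j}=4C_{2}n_{j}^{2}/q$, we obtain
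$$\PP^{h}_{z}(\tau_{n_{j}}\leq t_{j}/2)\geq e^{-C_{2}q}-e^{-2C_{2}q}\geq\tfrac12e^{-C_{2}q}.$$
From now on $q$ is the largest power of $3$ with $C_{2}q\leq\frac12\log J$. Let $A_{j}$ be the event that
$$\tau_{n_{j}}-\tau_{n_{j-1}}\leq t_{j}/2\quad\text{and}\quad h(X_{s})\geq\tfrac12h(X_{\tau_{n_{j}}})\text{ for all }s\in[\tau_{n_{j}},\tau_{n_{j+1}}].$$
Under $\PP^{h}$ the process $1/h(X_{s})$ is a positive supermartingale. By the maximal inequality and the strong Markov property, the conditional probability of $A_{j}$ given the path up to $\tau_{n_{j-1}}$ is at least $\frac14J^{-1/2}$. Using only even $j$, we see that the probability that no $A_{j}$ occurs is at most $e^{-c\sqrt{J}}$.

Furthermore, Lemma \ref{lemhit}(1), and Lemma \ref{lemhit}(2) with $n=n_{j+1}/3$ and parameter $9^{j}$, give
$$\PP^{h}(\tau_{n_{j-1}}>t_{j}/2)\leq Cq\,9^{-2j},\qquad\PP^{h}(\tau_{n_{j+1}}<2t_{j})\leq Ce^{-9^{j}/2}.$$
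Hence, outside an event of probability at most $J^{-2}$, some $A_{j}$ occurs and $[t_{j},2t_{j}]\subset[\tau_{n_{j}},\tau_{n_{j+1}}]$. Then $h(X_{s})\geq cn_{j}$ on $[t_{j},2t_{j}]$. Since $q\simeq\log J\simeq\log\log t_{j}$, we have $n_{j}\simeq\psi(t_{j})$, and (\ref{excursion}) follows.

\textbf{Step 3}. It remains to prove that, for some $c_{0}>0$ and every large $r_{0}$, the set
$$F=\{\xi\in\Lambda: h(\xi_{r})\leq c_{0}\psi(r)\text{ for all }r\geq r_{0}\}$$
is $\mathcal{H}^{\Phi}$-null. Put $T=(Jn_{*})^{2}$, and let $F'$ be the $e^{-5T}$-neighbourhood of $F$. If $\xi\in F'$, then there is $\eta\in F$ with $d(\xi_{r},\eta_{r})\leq C$ for all $r\leq5T$. The points $\eta_{r}$ lie at bounded distance from the convex hull of $\Lambda$, on which $h\geq c$ by Lemma \ref{lemgreen}. By (B2), rotation invariance and the Harnack inequality, for large $J$ the following event $\mathcal{A}$ has $\PP^{\xi}$-probability at least $\frac12$ for every $\xi\in F'$:
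$$\min_{s\in[t,2t]}h(X_{s})\leq C_{3}c_{0}\psi(t)\ \text{ for all }t\in[J,T],\qquad\text{and}\qquad\sup_{s\geq T}h(X_{s})\geq c.$$
Here $C_{3}$ does not depend on $c_{0}$ or $r_{0}$, and we fix $c_{0}<c_{1}/C_{3}$. It follows that $\sigma(F')\leq2\PP(\mathcal{A})$.

The event $\mathcal{A}$ excludes (\ref{excursion}), which depends only on the path up to $\tau_{n_{*}}$. Since $h\simeq n_{*}$ on $\bS_{n_{*}}$, Step 2 gives
$$\PP(\mathcal{A},\ \tau_{n_{*}}\leq T)\leq\frac{C}{n_{*}J^{2}}.$$
On the other hand, $w=\min(h,1)$ is superharmonic. Hence $w(X_{t})$ is a supermartingale, and $\EE[w(X_{t});\tau_{n_{*}}>t]$ decreases in $t$. By the maximal inequality, Lemma \ref{lemgreen} and (\ref{flare}),
$$\PP(\mathcal{A},\ \tau_{n_{*}}>T)\leq C\,\EE[w(X_{T});\tau_{n_{*}}>T]\leq\frac{C}{T}\int_{U_{n_{*}}}G(o,\cdot)w\,d\mu\leq\frac{Cn_{*}}{T}=\frac{C}{n_{*}J^{2}}.$$
Thus $\sigma(F')\leq C/(J\sqrt{T})$, and $F$ can be covered by at most $Ce^{10T}/(J\sqrt{T})$ discs of diameter $e^{-5T}$. The sum of $\Phi$ over this cover is at most
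$$\frac{C\psi(5T)}{J\sqrt{T}}\leq\frac{C\sqrt{\log J}}{J}.$$
Letting $J\to\infty$, we conclude that $\mathcal{H}^{\Phi}(F)=0$.
\end{proof}

\end{document}
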